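# Uniqueness for small Coulomb friction: true in two dimensions, false in three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Does the static Signorini problem with Coulomb friction have at most one solution when the friction coefficient is small? We answer this question for isotropic linear elasticity. In two dimensions it does: below a threshold independent of the loads, the solution is unique and depends Lipschitz continuously on them. In three dimensions it does not: on a fixed body, such as a spherical shell, every positive friction coefficient admits a smooth load with two smooth solutions. For disjoint planar fractures in three dimensions, small friction gives uniqueness if and only if $\lambda+\mu$ has the same value on both sides of each fracture.

## 1. Introduction

### 1.1 The problem

Let $\Omega\subset\mathbb R^n$, $n=2,3$, be a bounded connected Lipschitz domain. Its boundary is divided into a clamped part $\Gamma_D\neq\emptyset$, a loaded part $\Gamma_N$ and a contact part $\Gamma_C\ne\emptyset$, all relatively open. We assume that $\overline{\Gamma_C}\cap\overline{\Gamma_D}=\emptyset$ and that $\partial\Omega$ is smooth near $\overline{\Gamma_C}$. For $n=2$, $\Gamma_C$ consists of finitely many arcs or closed curves with disjoint closures.

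Let $\mu>0$ and $3\lambda+2\mu>0$. Set
$$\mathbb C\xi=\lambda(\operatorname{tr}\xi)I+\mu(\xi+\xi^T),\qquad \sigma(u)=\mathbb C\nabla u,\qquad a(u,v)=\int_\Omega\sigma(u):\nabla v,$$
and $V=\{v\in H^1(\Omega)^n: v=0\text{ on }\Gamma_D\}$. The load is $\ell(v)=\int_\Omega f\cdot v+\int_{\Gamma_N}h\cdot v$, with $f,h\in L^2$.

Let $\nu$ be the **inward** unit normal, and let $v_\nu,v_\tau$ be the normal and tangential parts of $v$. A given Lipschitz field $u^0$ encodes the initial gap and, in a time step, the previous slip. The gap and slip of $u$ are
$$G=(u+u^0)_\nu,\qquad s=(u+u^0)_\tau .$$

A *solution* with friction coefficient $F>0$ is a field $u\in V$ for which there are a pressure $p$ and a tangential force $q$, in the dual of $H^{1/2}(\Gamma_C)$, such that
$$a(u,v)=\ell(v)+\langle p,v_\nu\rangle+\langle q,v_\tau\rangle\quad\text{for all }v\in V,\tag{1}$$
$$G\ge0,\qquad p\ge0,\qquad\langle p,G\rangle=0,\tag{2}$$
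$$\langle q,\xi\rangle\le F\langle p,|\xi|\rangle\ \text{ for all tangential }\xi,\qquad\langle q,s\rangle=-F\langle p,|s|\rangle.\tag{3}$$

### 1.2 Previous results

The problem goes back to Duvaut and Lions [1]. Existence for small $F$ is due to Nečas, Jarušek and Haslinger [2] and was extended by Eck and Jarušek [3]. Ballard and Iurlano [4] proved existence for every $F$ in two-dimensional isotropic bodies of class $C^{1,1}$.

Uniqueness for small $F$ was left open; see the introduction of [5]. The best results I know are the following.

* Hild [6] constructed multiple solutions for **large** friction coefficients.
* Renard [7] proved a **conditional** result: a solution whose slip satisfies an additional multiplier hypothesis is unique, if $F$ is below a threshold depending on that solution.
* Discrete problems have unique solutions below a **mesh-dependent** threshold (Haslinger [8]). Hild and Renard [9] obtained error estimates under the hypothesis of [7].
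* Ballard's small-friction counterexample [10] concerns the quasi-static evolution problem, not the static one.

This gap also limits numerical analysis. Droniou, Kumar, Masson and Singla [11] analyse contact on fractures with the simpler Tresca law, and point out that the available Coulomb error estimates need a mesh-dependent smallness assumption. The later work [12] also treats Tresca friction.

### 1.3 New results

For two loads, put $\mathcal D=\|f_1-f_2\|_{L^2(\Omega)}+\|h_1-h_2\|_{L^2(\Gamma_N)}$.

**Theorem 1.** *Let $n=2$. There are $F_0,C>0$, depending only on the geometry and on $\lambda,\mu$, with the following property. If $F\le F_0$ and $u_i$ is any solution with loads $(f_i,h_i)$, $i=1,2$, and the same $u^0$, then*
$$\|u_1-u_2\|_{W^{1,3/2}(\Omega)}\le C\mathcal D .$$
*In particular, there is at most one solution for each load.*

Together with [4], this gives well-posedness on smooth planar bodies.

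**Theorem 2.** *Let $n=3$, let $\Gamma_C$ be a union of connected components of $\partial\Omega$, and let $u^0$ be smooth. For **every** $F>0$ there is $f\in C^\infty(\overline\Omega)^3$ such that (1)–(3), with $h=0$, has two distinct solutions. Both are smooth in $\Omega\cup\Gamma_C$ and satisfy the contact laws pointwise, with $G=0$ and $p>0$.*

For a spherical shell clamped on its inner surface, both solutions lie in $C^\infty(\overline\Omega)^3$.

The third result concerns fractures. Let $\Gamma$ be a finite union of planar Lipschitz domains $\Gamma_j$ whose closures are disjoint and contained in $\Omega\subset\mathbb R^3$. The outer boundary now has only clamped and loaded parts. The Lamé coefficients are bounded and uniformly satisfy the positivity conditions above. Near each $\overline{\Gamma_j}$ they take constant values $\lambda_\pm,\mu_\pm$ on the two sides of its plane.

Let $\nu$ point to the $+$ side, and take $u^0=0$. Define $V$ using $H^1(\Omega\setminus\overline\Gamma)$, and replace traces in (1)–(3) by jumps $[v]=v^+-v^-$. The jumps are the $H^{1/2}$ functions on the planes with support in the sets $\overline{\Gamma_j}$, and $p,q$ belong to the dual of this space.

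**Theorem 3.**

*(a) Suppose $\lambda_++\mu_+=\lambda_-+\mu_-$ on every fracture, as in a homogeneous medium. Then there are $F_0,C>0$, independent of the loads, such that $\|u_1-u_2\|_V\le C\mathcal D$ for any two solutions with $F\le F_0$.*

*(b) Otherwise, for every $F>0$, some bounded, piecewise smooth body force admits two distinct solutions.*

The condition in (a) is the vanishing of Dundurs' second parameter. It is classical that this decouples normal and tangential contact for two half-spaces [13]. In a bounded body the two remain coupled.

In the settings of Theorems 2 and 3(b), no discretisation can satisfy a convergent error estimate for every smooth solution, however small the fixed $F>0$ is. Some hypothesis on the solution, as in [9], is necessary there. I do not treat convergence rates, anisotropy or intersecting fractures.

### 1.4 The difficulty

For two solutions, write $p=p_1-p_2$ and $q=q_1-q_2$. Conditions (2) and (3) give
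$$\langle p,G_1-G_2\rangle\le0,\qquad \langle q,s_1-s_2\rangle\le-F\langle p,|s_1|-|s_2|\rangle.\tag{4}$$
The energy estimate does not close, because $s\mapsto|s|$ is not Lipschitz on $H^{1/2}$.

In two dimensions we cancel the last term in (4) with a matrix weight built from a holomorphic function. The method is inspired by Picone's identity and by Helson–Szegő weights. In three dimensions we make this term dominant by adding a fast oscillation, as in one step of convex integration.

## 2. Proof of Theorem 1

In this section $C$ depends only on the geometry and on $\lambda,\mu$. The constant $C_*$ may also depend on the data and the solutions. We decrease $F_0\le1/2$ finitely many times, always in terms of constants $C$.

Cover $\overline{\Gamma_C}$ by finitely many charts $R=J\times[0,y_0)$ that stay away from $\overline{\Gamma_D}$. Here $x\in J$ is arclength and $y$ is distance to the boundary. Write $\hat v=(v\cdot\tau,v\cdot\nu)$ for the components in the frame $(\tau(x),\nu(x))$. If $\mathcal J$ is the Jacobian of the chart, then
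$$\mathcal J\,\sigma(u):\nabla v=A\nabla\hat u:\nabla\hat v+\text{lower-order terms},\qquad |A-\mathbb C|\le Cy.\tag{5}$$
The lower-order terms have smooth coefficients and are bilinear in $(\hat u,\nabla\hat v)$, $(\nabla\hat u,\hat v)$ or $(\hat u,\hat v)$. We fix $y_0$ small enough for the absorption leading to (13).

### 2.1 Every solution is Hölder continuous

**Lemma 4.** *There is $\gamma>0$, depending only on the geometry and on $\lambda,\mu$, such that for $F\le F_0$ every solution is $C^{0,\gamma}$ on compact subsets of each chart $R$.*

*Proof.* We use Widman's hole-filling argument. Extend $(s,G)$ to the chart as the components of $u+u^0$. Let $B_r$ be a small half-disc centred at $(x_0,0)$. Let $\psi$ be a cutoff equal to $1$ on $B_r$ and supported in $B_{2r}$, with $|\nabla\psi|\le C/r$.

Let $c=(c_1,c_2)$ be the mean of $(s,G)$ on one of the two boundary segments $2r<\pm(x-x_0)<3r$. If $\overline{B_{2r}}$ meets $\overline{\Gamma_C}$, one of these segments lies in $\Gamma_C$. We choose that one, so that $c_2\ge0$.

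Define $W$ by $\hat W=(s,G)-c$, and test (1) with
$$v=\psi^2\big(W-F|s-c_1|\nu\big).$$
Since $0\le\psi^2G\le G$ on $\Gamma_C$, we have $\langle p,\psi^2G\rangle=0$. The contact terms therefore equal
$$\langle q,\psi^2(s-c_1)\rangle-F\langle p,\psi^2|s-c_1|\rangle-c_2\langle p,\psi^2\rangle\le0 .$$

The bound $|c|\le C_*r^{-1/2}$ gives $\|\nabla(W-u)\|_{L^2(B_{2r})}\le C_*r^{1/2}$. The Sobolev and trace embeddings into $L^4$ give $|\ell(v)|\le C_*r^{1/4}\|v\|_{H^1}$. Hence $a(W,v)\le C_*r^{1/4}\|v\|_{H^1}$.

Put $T_1=\|\psi W\|_{H^1}$ and $T_2=r^{-1}\|W\|_{L^2(B_{3r}\setminus B_r)}$. Korn's inequality and the identity
$$a(\psi W,\psi W)=a(W,\psi^2W)+\int\mathbb C(W\otimes\nabla\psi):(W\otimes\nabla\psi)$$
yield
$$T_1^2\le CT_2^2+CF(T_1+T_2)^2+C_*r^{1/4}(T_1+T_2).$$

Let $e(r)=\int_{B_r}|\nabla(s,G)|^2$. For small $F$ we absorb $T_1$ and apply Poincaré's inequality to $T_2$, obtaining
$$e(r)\le C\big(e(3r)-e(r)\big)+C_*r^{1/2}.$$
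Adding $Ce(r)$ to both sides and iterating gives $e(r)\le C_*r^{2\gamma}$, where $\gamma$ depends only on $C$.

The same recursion holds on interior discs, with $v=\psi^2W$ and $c$ the mean over the annulus. Morrey's Dirichlet growth theorem completes the proof. ∎

### 2.2 A family of weights

Let $\mathbb H=\{y>0\}$ and $\beta=\mu/(\lambda+2\mu)\in(0,1)$. Let $\theta\in H^1(\mathbb H)\cap C^{0,\gamma}(\overline{\mathbb H})$ have compact support in $R$ and satisfy $|\theta|\le1$. For $z=x+iy$ define
$$\rho+i\alpha=\frac1\pi\int_{\mathbb R}\frac{\arctan(\beta F\theta(t,0))}{t-z}\,dt,\qquad \Phi=e^{\rho+i\alpha}=\omega+iQ,$$
$$\phi=(\omega,\beta^{-1}Q)-(\beta^{-1}-1)\,y\nabla Q .$$
The field $\phi$ is Westergaard's classical solution of the Lamé system with zero boundary shear.

The function $\alpha$ is a Poisson integral. Thus $|\tan\alpha|\le\beta F$ in $\mathbb H$, $\tan\alpha=\beta F\theta$ on $\partial\mathbb H$, and $\omega\le e^\rho\le2\omega$. The Cauchy–Riemann equations give
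$$|\nabla Q|=e^\rho|\nabla\alpha|,\qquad\nabla Q\cdot\nabla\tan\alpha=\frac{e^\rho|\nabla\alpha|^2}{\cos\alpha}\ge e^\rho|\nabla\alpha|^2.\tag{6}$$

**Lemma 5.** *For $F\le F_0$ the following hold, with constants independent of $\theta$.*

*(a) $|\phi-\omega e_1|+y|\nabla\phi|\le CF\omega$.*

*(b) $\|\Phi^{\pm1}-1\|_{L^6(\mathbb R+iy)}\le CF$ for all $y\ge0$, and $\sup\omega\le(2+[\theta]_{C^{0,\gamma}})^{CF}$.*

*(c) If $U\in H^1(\mathbb H)^2$ has bounded support, then $\int\omega|\nabla U|^2\le C\int\omega|\nabla U+\nabla U^T|^2$, with an absolute constant $C$.*

*(d) The functions $\omega$ and $\phi$ are bounded and have gradients in $L^2(\mathbb H)$. The trace of $\phi$ is $\omega\,(1,F\theta)$. For $\zeta\in H^1(\mathbb H)^2$ with bounded support,*
$$\int_{\mathbb H}\mathbb C\nabla\phi:\nabla\zeta=2(\lambda+\mu)\int_{\mathbb H}\nabla Q\cdot\nabla\zeta_2.\tag{7}$$

*Proof.* (a) Interior estimates give $y|\nabla\alpha|+y^2|\nabla^2\alpha|\le CF$. Hence $|Q|+y|\Phi'|+y^2|\Phi''|\le CF\omega$.

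(b) Splitting the singular integral at distance $(2+[\theta]_{C^{0,\gamma}})^{-1/\gamma}$ gives $|\rho|\le CF\log(2+[\theta]_{C^{0,\gamma}})$ on $\mathbb R$. The maximum principle extends this bound to $\mathbb H$.

The functions $\Phi^{\pm1}-1$ are bounded and $O(1/|z|)$, so they belong to the Hardy space of exponent $6$. On $\mathbb R$ their imaginary parts vanish outside $J$ and are bounded by $F|\Phi^{\pm1}|$. M. Riesz's theorem gives
$$\|\Phi^{\pm1}-1\|_{L^6(\mathbb R)}\le CF\big(1+\|\Phi^{\pm1}-1\|_{L^6(\mathbb R)}\big).$$
Absorb the last term. The norms on horizontal lines are no larger than the boundary norm.

(c) We have $|\nabla\rho|\le CF/y$. Extend $\rho$ evenly in $y$. On a square of side $r$ within distance $r$ of the axis, $\rho$ differs from a constant by at most $CF(1+\log(2r/|y|))$. On any other square its oscillation is at most $CF$. For small $F$, therefore, $e^\rho$ is a Muckenhoupt $A_2$ weight with an absolute bound. Also $e^{\rho(x,2y)}$ and $e^{\rho(x,y)}$ are comparable.

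Extend $U$ by Nitsche's reflection [14]:
$$U(x,-y)=\big(3U_1(x,y)-2U_1(x,2y),\,-3U_2(x,y)+4U_2(x,2y)\big).$$
Each strain component of the extension is a combination of strain components at $(x,y)$ and $(x,2y)$. On $\mathbb R^2$ the gradient is obtained from the strain by products of Riesz transforms. These are bounded on $L^2$ with an $A_2$ weight, with norm controlled by the $A_2$ constant [15]. This proves (c).

(d) Dirichlet's principle gives $\nabla\alpha\in L^2$, so $\nabla Q\in L^2$. Interior estimates then give $y\nabla^2Q\in L^2$. Thus $y\nabla Q$ is $H^1$ on bounded subsets of $\mathbb H$. Its trace is zero, because its quotient by $y$ is in $L^2$. This identifies the trace of $\phi$.

Let $\nabla^\perp=(-\partial_y,\partial_x)$. Using $\omega_x=Q_y$ and $\omega_y=-Q_x$, one finds that the two rows of $\mathbb C\nabla\phi$ are
$$-2(\lambda+\mu)\nabla^\perp(yQ_y),\qquad 2(\lambda+\mu)\big(\nabla Q+\nabla^\perp(yQ_x)\big).$$
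The rotated gradient of a function with zero trace is orthogonal to gradients. This gives (7). ∎

### 2.3 The test function

Let $u=u_1-u_2$, $p=p_1-p_2$ and $q=q_1-q_2$.

Each $p_i$ is a positive functional on a space containing the constants, so it defines a finite measure on $\overline{\Gamma_C}$. By (3), so does $q_i$, and $|q_i|\le Fp_i$. Pairings with continuous $H^{1/2}$ functions are integrals against these measures. By Lemma 4, conditions (2) and (3) give the identities of measures $G_ip_i=0$ and $s_iq_i=-F|s_i|p_i$.

Choose smooth cutoffs $\chi_j\ge0$, compactly supported in the charts, with $\sum\chi_j^2\le1$ in $\Omega$ and equality on $\overline{\Gamma_C}$. We work in one chart and drop the index $j$. Put
$$U=(w,g)=\chi\hat u,\qquad m=\chi(|s_1|-|s_2|),$$
extended by zero to $\mathbb H$. These functions lie in $H^1\cap C^{0,\gamma}$, and $|m|\le|w|$. As measures on $\overline{\Gamma_C}$,
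$$wq\le-Fmp,\qquad p\le0\text{ on }\{g>0\},\qquad p\ge0\text{ on }\{g<0\}.\tag{8}$$

For $0<\eta<1$ and $\delta=\eta^4$, define
$$\vartheta=\frac{mw}{w^2+\eta^2},\qquad S=\frac{\delta\vartheta+wg}{\delta+g^2},\qquad\theta=\max(-1,\min(1,S)).$$
Construct $\omega$ and $\phi$ from this $\theta$. Below, $o(1)$ denotes a quantity that tends to zero as $\eta\to0$, with $F,u_1,u_2$ fixed.

Directly from the definitions,
$$|\vartheta|\le1,\quad|\vartheta w-m|\le\eta,\quad|\nabla\vartheta|\le\frac{|\nabla m|+|\nabla w|}{\eta},\quad[\theta]_{C^{0,\gamma}}\le C_*\eta^{-4}.$$
For small $F_0$, Lemma 5(b) gives $\sup\omega\le C_*\eta^{-1/2}$. Consequently
$$\eta\sup\omega=o(1),\qquad\delta\int\omega|\nabla\vartheta|^2=o(1).\tag{9}$$

On $\{|S|<1\}$ we have $|wg|\le2\delta+g^2$ and
$$(\delta+g^2)\nabla S=\delta\nabla\vartheta+g\nabla w+(w-2Sg)\nabla g.$$
Elsewhere $\nabla\theta=0$ almost everywhere. Therefore
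$$|g||\nabla\theta|\le\sqrt\delta\,|\nabla\vartheta|+C|\nabla U|.\tag{10}$$

Next, $\theta-\vartheta$ lies between $0$ and $S-\vartheta=g(w-g\vartheta)/(\delta+g^2)$. If $|w|\ge|g|$, this gives $gw(\theta-\vartheta)\ge0$. If $|w|<|g|$, then $F|(\theta-\vartheta)w|\le|g|$. Hence the function $g+F(\theta-\vartheta)w$ vanishes where $g=0$, and its product with $g$ is nonnegative. By (8),
$$wq+(g+F\theta w)p\le F(\vartheta w-m)p\le\eta(p_1+p_2).\tag{11}$$

Let $M$ be the matrix with columns $\phi$ and $\omega e_2$. Define $z_j\in V$ by $\hat z_j=\chi_j(M_j-I)U_j$, and set
$$v=u+\sum_jz_j .$$
On $\Gamma_C$ we have $\hat v=\sum_j\chi_j\omega_j\,(w_j,\ g_j+F\theta_jw_j)$.

Put $L=\|u\|_{W^{1,3/2}(\Omega)}$. This norm controls $\|u\|_{L^6(\Omega)}$ and $\|u\|_{L^3(\partial\Omega)}$. Lemma 5 gives
$$\|M-I\|_{L^6(R)}+\|M-I\|_{L^6(J)}\le CF.$$
Hence $\|v\|_{L^2(\Omega)}+\|v\|_{L^2(\partial\Omega)}\le CL$. Subtracting the two equations (1) and using (9) and (11), we obtain
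$$a(u,v)\le C\mathcal DL+o(1).\tag{12}$$

### 2.4 Coercivity

Define
$$\varpi=1+\sum_j\chi_j^2(\omega_j-1),\qquad E=\int_\Omega\varpi\,\sigma(u):\nabla u,$$
and, in each chart, $N^2=\int\omega|\nabla U|^2$.

The weight $\varpi$ is a convex combination of $1$ and the $\omega_j$, so $\|\varpi^{-1}\|_{L^3}\le C$ by Lemma 5(b). Hölder's inequality and Korn's inequality in $W^{1,3/2}$ give $L^2\le CE$.

By (5),
$$\big|A\nabla U:\nabla U-\chi^2\mathcal J\,\sigma(u):\nabla u\big|\le C|u|(|u|+|\nabla u|),$$
and the right side has $L^{6/5}$ norm at most $CL^2$. For small $y_0$, Lemma 5(c) and the bound $|A-\mathbb C|\le Cy_0$ give $N^2\le C\int\omega A\nabla U:\nabla U$. It follows that
$$L^2+N^2\le CE,\tag{13}$$
$$\int_{\mathbb H}(\omega-1)A\nabla U:\nabla U=\int_\Omega\chi^2(\omega-1)\,\sigma(u):\nabla u+O(FE).\tag{14}$$

The next two lemmas control the terms in which the weight is differentiated. Both use the particular choice of $\theta$.

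**Lemma 6.** $\displaystyle\int_{\mathbb H} g^2\,\frac{|\nabla\phi|^2+|\nabla\omega|^2+|\nabla Q|^2}{\omega}\le CF^2N^2+o(1).$

*Proof.* Let $P^2=\int g^2e^\rho|\nabla\alpha|^2$, which is finite. The function $g^2(\tan\alpha-\beta F\theta)$ has zero trace and $Q$ is harmonic, so their gradients are orthogonal. By (6),
$$P^2\le F\int e^\rho|\nabla\alpha|\,|g|\,\big(|g||\nabla\theta|+4|\nabla g|\big).$$
Now (9) and (10) give $P\le CFN+o(1)$.

The function $\Upsilon=\Phi^{-1/2}\Phi'$ is holomorphic, and $|\Upsilon|^2=e^\rho|\nabla\alpha|^2\le CF^2\omega/y^2$. Apply Caccioppoli's inequality with cutoff $(y-t)_+g$ and let $t\downarrow0$:
$$\int y^2g^2|\Upsilon'|^2\le C\int(g^2+y^2|\nabla g|^2)|\Upsilon|^2\le CP^2+CF^2N^2.$$
Each gradient in the statement is bounded by $C(|\Phi'|+y|\Phi''|)\le C\omega^{1/2}(|\Upsilon|+y|\Upsilon'|)$. ∎

**Lemma 7.** $\displaystyle\int_{\mathbb H}\nabla Q\cdot\nabla(wg)\ge-CFN^2-o(1).$

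*Proof.* The definition of $S$ gives
$$wg=g^2\theta+\delta(\theta-\vartheta)+\zeta,\qquad\zeta=(\delta+g^2)(S-\theta).$$
We treat the three terms in turn.

By Lemma 6, (9) and (10), $\big|\int\nabla Q\cdot\nabla(g^2\theta)\big|\le CFN^2+o(1)$.

In the second term we may replace $\theta$ by $\tan\alpha/(\beta F)$. Indeed, the two have the same trace, and at infinity $\alpha=O(|z|^{-1})$ and $\nabla Q=O(|z|^{-2})$. Since $\beta F\le1$, (6) gives
$$\delta\int\nabla Q\cdot\nabla(\theta-\vartheta)\ge\delta\int e^\rho\big(|\nabla\alpha|^2-|\nabla\alpha||\nabla\vartheta|\big)\ge-\frac\delta4\int e^\rho|\nabla\vartheta|^2,$$
which is $o(1)$ by (9).

Finally, $\zeta$ is continuous, belongs to $H^1$ and has compact support. Near a boundary point where $\zeta>0$ we have $\theta=1$. There the boundary value of $\alpha$ is constant and equal to its global maximum. By reflection, $\rho+i\alpha$ extends holomorphically across the boundary near that point, with $\alpha_y\le0$ and $\rho_y=-\alpha_x=0$ on the boundary. Hence $Q_y\le0$ there. For $t>0$, Green's formula gives
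$$\int_{\mathbb H}\nabla Q\cdot\nabla(\zeta-t)_+=-\int_{\mathbb R}Q_y\,(\zeta-t)_+\ge0.$$
In the same way $Q_y\ge0$ where $\zeta<0$, so $\int\nabla Q\cdot\nabla(-\zeta-t)_+\le0$. Letting $t\downarrow0$ gives $\int\nabla Q\cdot\nabla\zeta\ge0$. ∎

*End of the proof.* We have
$$\nabla(MU)=M\nabla U+g\,e_2\otimes\nabla\omega+w\nabla\phi .$$
Pair each term with $A\nabla U$ and integrate.

* The first gives $\int\omega A\nabla U:\nabla U+O(FN^2)$, by Lemma 5(a).
* The second is $O(FN^2)+o(1)$, by Lemma 6.
* In the third, replacing $A$ by $\mathbb C$ costs at most $CF\int\omega|U||\nabla U|\le CFL^2$, by Lemma 5(a).

For what remains of the third term, use
$$w\nabla U=\nabla\big(\tfrac12w^2,\ wg\big)-g\,e_2\otimes\nabla w.$$
By (7) and Lemmas 6 and 7,
$$\int w\,\mathbb C\nabla\phi:\nabla U\ge2(\lambda+\mu)\int\nabla Q\cdot\nabla(wg)-C\int|g||\nabla\phi||\nabla w|\ge-CFN^2-o(1).$$
Write $Z=(M-I)U$. Together with (13), these bounds prove
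$$\int A\nabla U:\nabla Z\ge\int(\omega-1)A\nabla U:\nabla U-CFE-o(1).\tag{15}$$

By (5), $a(u,z_j)$ differs from the left side of (15) by lower-order terms with smooth compactly supported coefficients. Integrate by parts in those that contain $\hat u\,\nabla Z$. The difference is then bounded by
$$C\int_R(|u|+|\nabla u|)|Z|+C\int_J|u||Z|\le CFL^2 .$$

Sum over the charts, add $a(u,u)$ and use (14). The result is
$$a(u,v)\ge(1-CF)E-o(1).$$
For small $F_0$, (12) and (13) now give $L^2\le C\mathcal DL+o(1)$. Since $L$ does not depend on $\eta$, letting $\eta\to0$ proves Theorem 1. ∎

## 3. Non-uniqueness in three dimensions

We construct an unloaded elastic field whose boundary data are the difference of two admissible contact states. The load is chosen last.

### 3.1 A criterion for a difference of two contact states

In an orthonormal tangent frame, write $(X,Y)^\perp=(Y,-X)$. For tangent vectors $e,q$ and a scalar $p$, consider the condition
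$$|q|>F|p|,\qquad\sqrt{|q|^2-F^2p^2}\;\,e\cdot q<Fp\;e\cdot q^\perp.\tag{16}$$
It is open, and it is invariant under multiplication of $(q,p)$ by a positive number.

**Lemma 8.** *Let $q$ be a smooth tangent field and $p$ a smooth function on a compact surface. Let $D$ be a closed coordinate disc, let $\varphi\ge0$ be smooth and supported in $D$, and let $e$ be a smooth tangent field near $D$. Assume (16) on $D$. Then there are smooth $(s_i,q_i,p_i)$, $i=1,2$, with $s_i$ supported in $D$, such that*
$$p_i>0,\qquad|q_i|\le Fp_i,\qquad q_i\cdot s_i=-Fp_i|s_i|,$$
$$s_1-s_2=\varphi e,\qquad q_1-q_2=q,\qquad p_1-p_2=p.$$

*Proof.* Near $D$, let $r=\sqrt{|q|^2-F^2p^2}$. For a constant $T>0$ set
$$q_{1,2}=\frac{Fp\cosh T\;q+r\sinh T\;q^\perp}{2|q|}\pm\frac q2,\qquad p_{1,2}=\frac{|q|\cosh T}{2F}\pm\frac p2 .$$
Expanding the squares shows that $|q_i|=Fp_i>0$.

Solving $e=-a_1q_1+a_2q_2$ gives
$$a_2-a_1=\frac{2\,e\cdot q^\perp}{r|q|\sinh T},\qquad a_1+a_2=\frac2{|q|^2}\Big(\frac{Fp}{r}\coth T\;e\cdot q^\perp-e\cdot q\Big).$$
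As $T\to\infty$, the first expression tends to zero and the second has a positive limit by (16), uniformly on $D$. Fix $T$ so large that $a_1,a_2>0$ on $D$, and put $s_i=-\varphi a_iq_i$.

Outside $D$ both slips vanish, so we only need $p_i>0$, $|q_i|\le Fp_i$ and the prescribed differences. For a large constant $\Pi$, the pairs $(q_1,p_1)=(q,\Pi+p)$ and $(q_2,p_2)=(0,\Pi)$ have these properties everywhere. Interpolate between the two choices with a cutoff equal to $1$ on $D$. The friction cone is convex, so the properties are preserved. ∎

### 3.2 Half-space operators

Consider the finite-energy Lamé solution $z$ in $\{x_3>0\}$ with boundary force $t$. Take the Fourier transform in $(x_1,x_2)$, and split tangential vectors into components parallel and perpendicular to the frequency $\xi$. The Boussinesq–Cerruti formulas [13] become
$$|\xi|z_\perp=\mathsf T\,t_\perp,\qquad|\xi|\begin{pmatrix}z_\parallel\\ z_3\end{pmatrix}=\begin{pmatrix}\mathsf L&i\mathsf B\\-i\mathsf B&\mathsf L\end{pmatrix}\begin{pmatrix}t_\parallel\\ t_3\end{pmatrix},\tag{17}$$
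with $\mathsf T=1/\mu$, $\mathsf B=1/(2(\lambda+\mu))$ and $\mathsf L=\mathsf T/2+\mathsf B$.

Reflection in the plane changes the sign of $\mathsf B$. So (17) also relates the jump to the contact force between two half-spaces, with
$$\mathsf T=\frac1{\mu_+}+\frac1{\mu_-},\quad\mathsf L=\frac{\mathsf T}2+b_++b_-,\quad\mathsf B=b_+-b_-,\quad b_\pm=\frac1{2(\lambda_\pm+\mu_\pm)}.$$
A rigid obstacle is the case $1/\mu_-=b_-=0$. Thus $\mathsf B\ne0$ in Theorem 2, and on at least one fracture in Theorem 3(b).

By (17), a purely tangential displacement or jump $w$ produces the forces
$$\mathcal Qw=k_T|D|w-(k_L-k_T)\nabla|D|^{-1}\operatorname{div}w,\qquad\mathcal Pw=k_0\operatorname{div}w,$$
where $|D|=(-\Delta)^{1/2}$ and
$$k_T=\frac1{\mathsf T},\qquad k_L=\frac{\mathsf L}{\mathsf L^2-\mathsf B^2},\qquad k_0=\frac{\mathsf B}{\mathsf L^2-\mathsf B^2}.$$
We have $\mathsf B^2/\mathsf L<b_++b_-$. The condition $3\lambda+2\mu>0$ gives $\mathsf L<2\mathsf T$. Hence $\mathsf T/2<1/k_L<2\mathsf T$, that is,
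$$2k_L-k_T>0,\qquad2k_T-k_L>0.\tag{18}$$

### 3.3 The oscillating slip

Let $B\subset\mathbb R^2$ be the open unit disc. Fix $\varphi\in C^\infty(\mathbb R^2)$ that is positive in $B$ and zero elsewhere.

**Proposition 9.** *Let $k_0\neq0$ and $F>0$. There is a smooth vector field $e$ on $\mathbb R^2$ such that $w=\varphi e$ is not identically zero and $(e,\mathcal Qw,\mathcal Pw)$ satisfies (16) on $\overline B$.*

*Proof.* **Step 1: a sufficient condition.** Define the Lipschitz, positively homogeneous function
$$\Psi(Y,Z)=\max\{-|Z|,\ |Z|-2|Y-2Z|\}.$$
We claim that $X<\Psi(Y,Z)$ implies (16) for $e=e_1$, $q=(X,Y)$ and $Fp=Z$. With $r=(X^2+Y^2-Z^2)^{1/2}$, we must show that $r>0$ and $rX<ZY$.

If $X<-|Z|$, then $r>|Y|$ and $rX<-|Z||Y|$. Otherwise $-|Z|\le X<|Z|$ and $|Y-2Z|<|Z|$. Then $Y$ and $Z$ have the same sign and $|Y|>|Z|$. Hence $0<r\le|Y|$ and $rX<r|Z|\le ZY$. This proves the claim.

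**Step 2: the base field.** Put $(X_0,Y_0)=\mathcal Q(\varphi e_1)$, $Z_0=F\mathcal P(\varphi e_1)$ and $\zeta_0=(Y_0,Z_0)$. On $\partial B$ the function $\varphi$ vanishes to infinite order. So $Z_0=0$ there, and the kernel of $\mathcal Q$ together with (18) gives
$$X_0(x)=-\frac1{2\pi}\int\frac{(2k_L-k_T)z_1^2+(2k_T-k_L)z_2^2}{|z|^5}\,\varphi(x-z)\,dz<0\qquad(x\in\partial B).$$
Since $\Psi\ge-|Z|$, we can choose $A\in C_c^\infty(B)$, $A\ge0$, with
$$X_0<\Psi(\zeta_0)+A\quad\text{on }\overline B.\tag{19}$$

**Step 3: a periodic profile.** A bar over a function denotes its mean over $t\in\mathbb T=\mathbb R/2\pi\mathbb Z$. Let $\mathcal H$ be the periodic Hilbert transform, with $\mathcal H\cos nt=\sin nt$.

For $0<r<1$, let $K_r=2\sum_{n\ge1}r^n\cos nt$, the Poisson kernel minus one. Then $\overline{|K_r|}\le2$. As $r\to1$, we have $K_r\to-1$ and $\mathcal HK_r\to\cot(t/2)$ almost everywhere. By Fatou's lemma, $\overline{|\mathcal HK_r|}\to\infty$.

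With $k=Fk_0/k_L\ne0$, set
$$Y_r=K_r-2k\mathcal HK_r,\qquad Z_r=-k\mathcal HY_r=-k\mathcal HK_r-2k^2K_r.$$
Then $Y_r-2Z_r=(1+4k^2)K_r$ is bounded in $L^1$, while $\overline{|Z_r|}\to\infty$. Therefore $c_r=\overline{\Psi(Y_r,Z_r)}\to+\infty$. The normalised profiles $\zeta_r=(Y_r,Z_r)/c_r$ satisfy $\overline{\Psi(\zeta_r)}=1$ and tend to zero almost everywhere.

Because $\Psi$ is Lipschitz and homogeneous, and $\zeta_0$ and $A$ are bounded,
$$\big|\Psi(\zeta_0+A\zeta_r)-\Psi(\zeta_0)-A\Psi(\zeta_r)\big|\le C\min(1,|\zeta_r|)$$
with $C$ independent of $x$ and $r$. The mean of the right side tends to zero. By (19), we can fix $r$ so that
$$\Theta(x,t)=\Psi\big(\zeta_0(x)+A(x)\zeta_r(t)\big)$$
satisfies $\overline\Theta>X_0$ on $\overline B$.

The function $\Theta-\overline\Theta$ is continuous, has zero mean in $t$ and has compact support in $B\times\mathbb T$. Mollifying it gives $\Xi\in C_c^\infty(B\times\mathbb T)$, of zero mean in $t$, with
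$$X_0+\Xi<\Psi(\zeta_0+A\zeta_r)\quad\text{on }\overline B\times\mathbb T.\tag{20}$$

**Step 4: realising the profile.** Define
$$W=|\partial_t|^{-1}\Big(\frac{\Xi}{k_T},\ \frac{AY_r}{k_Lc_r}\Big),\qquad w_N(x)=\varphi(x)e_1+N^{-1}W(x,Nx_2).$$
The symbol of $\mathcal Q$ is globally Lipschitz, and at $\xi=nNe_2$ it equals $|n|N\operatorname{diag}(k_T,k_L)$.

Expand $W=\sum_{n\ne0}W_n(x)e^{int}$. Freezing the symbol at $nNe_2$ in the $n$-th term produces a total uniform error of at most $CN^{-1}\sum_n\||\xi|\widehat{W_n}\|_{L^1}=O(N^{-1})$. Using also $\partial_t|\partial_t|^{-1}=-\mathcal H$, we obtain
$$\big(\mathcal Qw_N,\ F\mathcal Pw_N\big)=\big(X_0+\Xi,\ \zeta_0+A\zeta_r\big)\big|_{t=Nx_2}+O(N^{-1}).$$

Since $W$ has compact support in $B\times\mathbb T$, we can write $w_N=\varphi e^{(N)}$ with $e^{(N)}$ smooth and $e^{(N)}\to e_1$ uniformly. By (20) and Step 1, the leading terms range over a compact subset of the open set (16). Thus $e=e^{(N)}$ works for large $N$. ∎

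### 3.4 Proof of Theorem 2

Fix $w=\varphi e$ from Proposition 9. Place the origin at a point of $\Gamma_C$, with inward normal $e_3$. Use tangent-plane coordinates and a smooth orthonormal tangent frame that equals $(e_1,e_2)$ at the origin. For small $\epsilon$, $w(\cdot/\epsilon)$ defines a smooth tangent field $w^\epsilon$ on $\Gamma_C$, supported in the coordinate disc $D_\epsilon$ of radius $\epsilon$.

Let $z^\epsilon$ minimise $a(z,z)$ among the $z\in V$ with trace $w^\epsilon$ on $\Gamma_C$. Since $\Gamma_C$ is a closed smooth surface, $z^\epsilon$ is smooth in $\Omega\cup\Gamma_C$. It satisfies (1) with $\ell=0$ and smooth forces $(q^\epsilon,p^\epsilon)$.

Comparison with a rescaled fixed extension of $w$ gives $\|z^\epsilon\|_{H^1}^2\le C\epsilon$. So the fields $z^\epsilon(\epsilon\,\cdot)$ are bounded in $L^6$, with gradients bounded in $L^2$. Their domains and Dirichlet data converge smoothly on compact sets to the half-space and to $(w,0)$. By elliptic estimates up to the boundary, after flattening they converge locally in $C^1$ to the unique finite-energy half-space solution. Therefore
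$$\epsilon\,(q^\epsilon,p^\epsilon)(\epsilon x)\longrightarrow(\mathcal Qw,\mathcal Pw)(x)\quad\text{uniformly on }\overline B.$$
Fix $\epsilon$ so small that $(e(\cdot/\epsilon),q^\epsilon,p^\epsilon)$ satisfies (16) on $D_\epsilon$. Lemma 8 gives two smooth contact states $(s_i,q_i,p_i)$ whose difference is $(w^\epsilon,q^\epsilon,p^\epsilon)$.

Choose a smooth field $u_2$, supported in a collar of $\Gamma_C$, such that
$$u_2=s_2-u^0,\qquad-\sigma(u_2)\nu=q_2+p_2\nu\quad\text{on }\Gamma_C.$$
This only prescribes $u_2$ and its normal derivative, because the coefficient $\mu I+(\lambda+\mu)\nu\otimes\nu$ of that derivative in $\sigma(u_2)\nu$ is invertible.

Set $f=-\operatorname{div}\sigma(u_2)$ and $u_1=u_2+z^\epsilon$. Each $u_i$ satisfies (1) with this same $f$, with $h=0$ and with forces $(q_i,p_i)$. Its gap is zero and its slip is $s_i$, so (2) and (3) hold. Finally $u_1\ne u_2$, because $w^\epsilon\neq0$. ∎

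## 4. Proof of Theorem 3

**Part (b).** Place the origin inside a fracture with $\mathsf B\ne0$. Let $z^\epsilon$ minimise the energy among fields whose jump is $w(\cdot/\epsilon)$ on that fracture and zero on the others.

Near each $\overline{\Gamma_j}$, including its edge, $z^\epsilon$ solves a transmission problem across a whole plane, with smooth displacement jump and continuous traction. It is therefore smooth up to the plane from each side. The rescaling argument of §3.4 applies, and Lemma 8 gives smooth states $(s_i,q_i,p_i)$ on $\overline\Gamma$.

Extend $(q_2,p_2)$ smoothly to each plane, with support near $\overline{\Gamma_j}$. Choose $u_2$ supported near $\overline\Gamma$ and smooth on each side, with
$$u_2^+=s_2,\qquad u_2^-=0,\qquad-\sigma(u_2^\pm)\nu=q_2+p_2\nu$$
on the planes. Displacement and traction are then continuous off $\Gamma$. Let $f=-\operatorname{div}\sigma(u_2)$ on each side. Then $u_2$ and $u_2+z^\epsilon$ are distinct solutions with the same load.

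**Part (a).** Let $u=u_1-u_2$ and $p=p_1-p_2$. On a fracture $\Gamma_j$, put
$$g=G_1-G_2,\qquad w=s_1-s_2,\qquad m=|s_1|-|s_2|,$$
extended by zero to its plane.

Let $z$ be the finite-energy solution for two half-spaces with jump $(w,g)$ and continuous traction. Since $\mathsf B=0$, (17) shows that its pressure is $\mathsf L^{-1}|D|g$. Near $\overline{\Gamma_j}$, the field $u-z$ has no jump and solves the transmission problem with body force $f_1-f_2$. The local $H^2$ estimate on each side of the plane gives
$$p=\mathsf L^{-1}|D|g+r\ \text{ on }\Gamma_j,\qquad\|r\|_{L^2(\Gamma_j)}\le C(\|u\|_V+\mathcal D).\tag{21}$$

We now use a truncation in the spirit of Kato's inequality. For $\delta>0$, let
$$\xi=\max\big(-|w|,\ \min(|w|,\ m+g/\delta)\big).$$
This is an admissible normal jump. Since $|m|\le|w|$, the difference $\xi-m$ lies between $0$ and $g/\delta$. In particular $-G_2/\delta\le\xi-m\le G_1/\delta$. By (2),
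$$\langle p,\xi-m\rangle\le0.\tag{22}$$

Let $\tilde g,\tilde m,\tilde w$ be the harmonic extensions of $g,m,|w|$ to a half-space. Extend $\xi$ by
$$\tilde\xi=\max\big(-\tilde w,\ \min(\tilde w,\ \tilde m+\tilde g/\delta)\big).$$
Almost everywhere, $\nabla\tilde\xi$ equals either $\pm\nabla\tilde w$ or $\nabla\tilde m+\nabla\tilde g/\delta$. Hence
$$\langle|D|g,\xi\rangle=\int\nabla\tilde g\cdot\nabla\tilde\xi\ge-\|\nabla\tilde g\|_{L^2}\|\nabla\tilde w\|_{L^2}-\frac\delta4\|\nabla\tilde m\|_{L^2}^2.$$

Combine this with (21) and (22), using $|\xi|\le|w|$ and $\||w|\|_{H^{1/2}}\le\|w\|_{H^{1/2}}$. Letting $\delta\to0$ removes the only term that contains the $H^{1/2}$ norm of $m$, and leaves
$$-\langle p,m\rangle\le C(\|u\|_V+\mathcal D)\|u\|_V .$$

Sum over the fractures. By (1), (4) and Korn's inequality,
$$\|u\|_V^2\le C\mathcal D\|u\|_V+CF(\|u\|_V+\mathcal D)\|u\|_V .$$
For small $F$ this gives $\|u\|_V\le C\mathcal D$. ∎
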